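\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\bL}{\mathbf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\bs}{\backslash}

\begin{document}
\title[Quantum limits for products of hyperbolic planes]
{The Haar component of quantum limits for products of hyperbolic planes}
\author{Claude}
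\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact irreducible quotient of a product of $d\geq2$ hyperbolic planes, almost all joint eigenfunctions of the partial Laplacians are known to equidistribute. We show that all of them equidistribute up to an error of mass $2^{-d}$: every quantum limit has a Haar component of weight at least $1-2^{-d}$. The known entropy bounds give the weight $1/2$. No Hecke operators are used, and the partial eigenvalues may grow at unrelated rates. We also bound the quantum variance, and obtain a power saving for the number of eigenfunctions that are far from equidistributed.
\end{abstract}
\maketitle

\section*{Introduction}
When the geodesic flow of a compact manifold is ergodic, the Quantum Ergodicity Theorem \cite{Sn,Ze87,CdV} gives equidistribution of Laplacian eigenfunctions outside a subsequence of density zero. Rudnick and Sarnak \cite{RS} conjectured that in negative curvature no subsequence has to be removed. This is Quantum Unique Ergodicity (QUE).

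We study these questions on $X=\Gamma\bs\mathbb H^d$, where $d\geq 2$ and $\Gamma$ is an irreducible co-compact lattice in $\G=\PSL(2,\R)^d$. By an eigenfunction we always mean a normalized joint eigenfunction of the $d$ partial Laplacians. Kelmer \cite{Ke} proved quantum ergodicity in this setting: the quantum variance over a spectral window of unit size tends to zero. His theorem gives no rate, and it places no restriction on an individual sequence of eigenfunctions. (For the counterpart in which the space varies, see \cite{BMMP}.)

Three kinds of results are available for individual sequences. If $\Gamma$ is a congruence group and the functions are also Hecke eigenfunctions, then QUE holds \cite{Li06,SS}. Without Hecke operators, Brooks and Lindenstrauss \cite{BL} proved QUE when $d=2$ and one partial eigenvalue stays bounded, and left open the case where both grow. Finally, Anantharaman and Silberman \cite{AS}, extending \cite{An,AN}, bounded from below the entropy of quantum limits in regular spectral directions. On our spaces their bound is half of the maximal entropy. Together with Lindenstrauss's measure classification \cite{Li06} it gives a Haar component of weight at least $1/2$, whatever the value of $d$. Rivi\`ere and Wolf \cite{RW} recently obtained the same weight $1/2$ for higher rank actions on tori.

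In this paper we show that each of the $d$ planes contributes its own factor of $1/2$, so that the mass which may fail to equidistribute is exponentially small in the rank.

\subsection*{Results}
Let $Y=\Gamma\bs\G$, and let $\vol$ denote the Haar probability measure on $Y$ and on its quotients. For a nonempty $\J\subseteq\{1,\dots,d\}$ put $Y_\J=Y/\prod_{j\notin\J}K_j$, where $K_j$ is the rotation group of the $j$th factor. These are the energy shells of \cite{Ke}. An eigenfunction $\phi$ has spectral parameters $r_j\in[0,\infty)\cup i(0,\frac12]$, defined by $(\triangle_j+\frac14+r_j^2)\phi=0$. Its micro local lift $S_\phi$ is a distribution on $Y$ that projects to $|\phi|^2d\vol$ on $X$ (see section \ref{sLift}).

Any sequence of eigenfunctions $\phi_n$ with $\norm{r_n}\to\infty$ has a subsequence with the following properties, for some nonempty $\J$: the parameter $r_{n,j}$ tends to infinity for $j\in\J$ and converges for $j\notin\J$, and $S_{\phi_n}(a)\to\mu(a)$ for all $a\in C^\infty(Y_\J)$, where $\mu$ is a probability measure on $Y_\J$. We call $\mu$ a \emph{quantum limit of type $\J$}.

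\begin{thm}\label{tMain}
Every quantum limit $\mu$ satisfies
\[\mu\geq(1-2^{-d})\,\vol .\]
If its type is a proper subset of $\{1,\dots,d\}$, then $\mu=\vol$.
\end{thm}

The main case is the one where all the parameters tend to infinity. The second assertion is due to Brooks and Lindenstrauss when $d=2$, and we prove it for all $d$ by their method. Projecting to $X$ gives a statement about all eigenfunctions.

\begin{cor}
For any sequence of eigenfunctions with $\norm{r_n}\to\infty$ and any open set $U\subseteq X$,
\[\liminf_{n\to\infty}\int_U|\phi_n|^2\,d\vol\geq(1-2^{-d})\,\vol(U).\]
\end{cor}

Our second result makes Kelmer's theorem quantitative. Let $\{\phi_k\}$ be any orthonormal basis of eigenfunctions. For $\bL\in[\frac12,\infty)^d$ let $\I(\bL)=\{k:\norm{r_k-\bL}_\infty\leq\frac12\}$ and $N(\bL)=\sharp\I(\bL)$. By \cite[Theorem A]{Ke}, $N(\bL)\asymp L_1\cdots L_d$ when $\norm{\bL}$ is large.

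\begin{thm}\label{tVar}
Let $a\in C^\infty(Y_\J)$ and $\Lambda=\min_{j\in\J}L_j$. As $\Lambda\to\infty$,
\[\frac1{N(\bL)}\sum_{k\in\I(\bL)}|S_{\phi_k}(a)-\vol(a)|^2\ll_a(\log\Lambda)^{-|\J|}.\]
Moreover, for every $\epsilon>0$ there is $\kappa=\kappa(a,\epsilon)>0$ such that
\[\sharp\{k\in\I(\bL):|S_{\phi_k}(a)-\vol(a)|>\epsilon\}\ll_{a,\epsilon}N(\bL)\Lambda^{-\kappa}.\]
\end{thm}

In \cite[Theorem 2]{Ke} one has $\Lambda\asymp\norm{\bL}$, and the conclusion is that the variance is $o(1)$. In regular directions we get $(\log\norm{\bL})^{-d}$. For negatively curved manifolds the analogues of the two estimates are due to Zelditch \cite{Ze94} and to Anantharaman and Rivi\`ere \cite{AR}, and we follow their strategy.

\begin{rem}
One expects that $\mu=\vol$ always, and we do not prove this. The constant $2^{-d}$ bounds the mass of the zero entropy part of $\mu$, and the proof of that bound does not use irreducibility. For cat maps the same constant is attained: the $d$-fold tensor power of the half scarred states of \cite{FND} has a limit whose zero entropy part has mass exactly $2^{-d}$. This suggests that further progress needs a different input.
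\end{rem}

\section{Background and Notation}
\subsection{The group}
In $G=\PSL(2,\R)$ we write
\[A(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad
u_+(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad
u_-(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\]
so that
\begin{equation}\label{eConj}
A(-t)u_\pm(x)A(t)=u_\pm(e^{\pm t}x).
\end{equation}
For $t,x\in\R^d$ and $\alpha\in\{\pm1\}^d$, the elements $A(t)$ and $u_\alpha(x)$ of $\G=G_1\times\cdots\times G_d$ are defined componentwise. The diagonal subgroup of $G_j$ is $A_j=\{A_j(t)\}$. The group acts on functions on $Y$ by $(g\cdot a)(y)=a(yg)$, and we write $dy$ for $d\vol(y)$. Functions and measures on $Y_\J$ are viewed as $\prod_{j\notin\J}K_j$-invariant ones on $Y$. All implied constants may depend on $\Gamma$.

\subsection{Principal series}\label{sPS}
For real $r$, the unitary principal series $\rho_r$ of $G$ acts on $L^2(\R)$ by
\begin{equation}\label{ePS}
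\begin{aligned}
\rho_r(u_+(s))v(x)&=v(x+s),\\
\rho_r(u_-(s))v(x)&=|1+sx|^{-1-2ir}\,v\big(x/(1+sx)\big),\\
\rho_r(A(t))v(x)&=e^{(1/2+ir)t}v(e^tx).
\end{aligned}
\end{equation}
The generator $W=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ of the rotations acts as $-(1+2ir)x-(1+x^2)\partial_x$. With $\theta(x)=-\arctan x$, the functions
\[e_n(x)=\pi^{-1/2}(1+x^2)^{-1/2-ir}e^{2in\theta(x)},\qquad n\in\Z,\]
form an orthonormal basis. For $E^+=\left(\begin{smallmatrix}1&i\\i&-1\end{smallmatrix}\right)$ they satisfy
\begin{equation}\label{eRaise}
We_n=2in\,e_n,\qquad E^+e_n=(2ir+1+2n)e_{n+1}.
\end{equation}

Let $\phi$ be an eigenfunction with $r_j\geq1$ for $j\in\J$. Let $\rho=\bigotimes_{j\in\J}\rho_{r_j}$, acting on $L^2(\R^\J)$ with basis $e_n$, $n\in\Z^\J$. There is a unique isometry
\[\iota:L^2(\R^\J)\to L^2(Y_\J)\]
that is equivariant under $\prod_{j\in\J}G_j$ and sends $e_0$ to $\phi$. For $j\notin\J$ its image consists of eigenfunctions of $\triangle_j$ with parameter $r_j$. Orthogonal eigenfunctions give orthogonal images. These facts follow from the identity $\pr{g\cdot\phi}{\phi'}=\omega_r(g)\pr{\phi}{\phi'}$ for $\phi'\in L^2(X)$, where $\omega_r$ is the spherical function.

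\subsection{Entropy and rigidity}\label{sEnt}
A measure on $Y$ is \emph{recurrent} under a closed subgroup $H$ if, for every Borel set $B$ and almost every $y\in B$, the set $\{g\in H:yg\in B\}$ is unbounded. We use two published results.

\smallskip
\noindent\textbf{(L)} \cite[Theorem 1.1]{Li06}. Let $\nu$ be an $A_j$-invariant probability measure on $Y$ that is recurrent under $\prod_{i\neq j}G_i$, and almost all of whose $A_j$-ergodic components have positive entropy. Then $\nu$ is a combination of $G_j$-invariant algebraic measures. As $\Gamma$ is irreducible, all $G_j$-orbits are dense, so $\nu=\vol$.

\smallskip
\noindent\textbf{(H)} \cite{Hu}. If two commuting smooth diffeomorphisms $T,T'$ of a compact manifold preserve a probability measure $\nu$, then $h_\nu(TT')\leq h_\nu(T)+h_\nu(T')$.

\smallskip
For $\mathbf m\in[0,\infty)^d$, let $\Omega_{\mathbf m}(\delta)$ be the set of $g\in\G$ whose $j$th component, for every $j$, is represented by a matrix with diagonal entries within $\delta$ of $1$ and off-diagonal entries of size at most $\delta e^{-m_j}$. This set is compact and symmetric, and $\Omega_{\mathbf m}(\delta)^2\subseteq\Omega_{\mathbf m}(3\delta)$ for $\delta\leq\frac12$. We fix $\delta<\frac1{100}$ so small that $g\mapsto yg$ is injective on $\Omega_0(12\delta)$ for all $y\in Y$.

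\begin{lem}\label{lCover}
Let $\tau\in\{0,1\}^d$, and let $\nu$ be a finite measure that is invariant and has zero entropy under $A(\tau)$. For every $\epsilon>0$ there are sets $Z_m$, $m\in\mathbb N$, each a union of at most $e^{\epsilon m}$ sets $y\Omega_{m\tau}(\delta)$, with $\nu(Y\setminus Z_m)\to0$.
\end{lem}
\begin{proof}
We may assume that $\nu(Y)=1$. Take a finite partition $\mathcal P$ in which any two points of an atom differ by an element of $\Omega_0(\delta)$. Let $\mathcal P_m$ be the join of its translates by $A(i\tau)$, $|i|\leq m$. Suppose that $y$ and $yg$, with $g\in\Omega_0(\delta)$, lie in one atom of $\mathcal P_m$. By injectivity and induction, $A(-i\tau)gA(i\tau)\in\Omega_0(\delta)$ for $|i|\leq m$. Hence $g\in\Omega_{m\tau}(\delta)$. The entropy of $\mathcal P_m$ is $o(m)$, so by Markov's inequality the atoms of mass less than $e^{-\epsilon m}$ have total mass $o(1)$. There are at most $e^{\epsilon m}$ other atoms.
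\end{proof}

\subsection{Time averages}
The space $Y$ has a strong spectral gap (see \cite{KS}). By the standard bounds for matrix coefficients \cite{CHH}, there is then $c>0$ such that for $a\in C^\infty(Y)$ of mean zero,
\begin{equation}\label{eMix}
|\pr{A(t)\cdot a}{a}|\ll_a e^{-c\norm{t}},\qquad t\in\R^d.
\end{equation}
In particular each $A_j$ is mixing. We also need a large deviation bound.

\begin{lem}\label{lLD}
Let $a\in C^\infty(Y)$ be real with mean zero, and let $\epsilon>0$. There are $\ell,c'>0$ such that for all $n\geq1$,
\[\vol\Big\{y:\Big|\frac1n\sum_{i=1}^na(yA_1(i\ell))\Big|>3\epsilon\Big\}\leq4e^{-c'n}.\]
\end{lem}
\begin{proof}
In this proof $u_\pm$ lie in $G_1$. For all large $\ell$ we have
\[\Big|\int_0^1a(yu_+(x)A_1(\ell))\,dx\Big|\leq\epsilon\qquad\text{for every }y\in Y.\]
This is Margulis's thickening argument. Thicken the arc by a small neighborhood of the identity in $u_-(\R)A_1\times\prod_{j>1}G_j$, a group which is not expanded by the flow. The resulting densities form a compact subset of $L^2(Y)$ as $y$ varies, so mixing applies to them uniformly.

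Choose such an $\ell$ with $e^\ell\in\mathbb N$, and so large that $a$ varies by at most $\epsilon$ along $u_+$-arcs of length $e^{-\ell}$. Fix $y$, and regard $\xi_i(x)=a(yu_+(x)A_1(i\ell))$ as random variables on $[0,1]$. Let $\mathbb E_i$ be the conditional expectation for the partition into intervals of length $e^{-i\ell}$. By \eqref{eConj}, $|\mathbb E_{i-1}\xi_i|\leq\epsilon$ and $|\xi_i-\mathbb E_{i+1}\xi_i|\leq\epsilon$. For $i$ of a fixed parity, the variables $\mathbb E_{i+1}\xi_i-\mathbb E_{i-1}\xi_i$ are bounded martingale differences. By Azuma's inequality, $|\sum_{i\leq n}\xi_i|>3\epsilon n$ has probability at most $4e^{-c'n}$. Now integrate over $y$.
\end{proof}

\section{Outline of proof}
Quantum limits of type $\J$ are invariant under $A_j$ for each $j\in\J$. This is well known, and is recovered in section \ref{sLift}. The theorems rest on three further properties.

\begin{prop}[Uncertainty]\label{pThin}
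Let $\mu$ be a quantum limit of type $\{1,\dots,d\}$, and write $\one=(1,\dots,1)$. If $Z_m$ is a union of at most $e^{m/2}$ sets $y\Omega_{m\one}(\delta)$, then
\[\limsup_{m\to\infty}\mu(Z_m)\leq2^{-d}.\]
\end{prop}

\begin{prop}[Bounded parameters]\label{pBounded}
Let $\mu$ be a quantum limit of type $\J$, with $1\in\J$ and $d\notin\J$. Then $\mu=\vol$.
\end{prop}

\begin{prop}[Local Weyl bound]\label{pWeyl}
Let $\Lambda=\min_{j\in\J}L_j$ be large and put $T=\frac14\log\Lambda$. There are probability measures $\mu_k$ on $Y_\J$, for $k\in\I(\bL)$, such that $\sum_k\mu_k\leq CN(\bL)\vol$ with $C$ depending only on $\Gamma$, and
\[\mu_k(A(t)\cdot a)=S_{\phi_k}(a)+O_a(\Lambda^{-1/4})\]
for all $a\in C^\infty(Y_\J)$ and $t\in[0,T]^\J$.
\end{prop}

The first property is the main new point. The lift is invariant for times $t$ in the box $|t_j|\leq\frac12\log r_j$. We view one fixed finite dimensional subspace of the representation from each of the $2^d$ corners of this box. Each corner gives an orthonormal basis of the subspace, and two such bases differ by a Fourier transform in at least one variable. In each basis, a proportion $\mu(Z_m)$ of the mass sits on a very sparse set of vectors. These $2^d$ sparse sets are almost orthogonal, which forces $2^d\mu(Z_m)\leq1+o(1)$.

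For two dimensional cat maps, the idea that evolution up to the Ehrenfest time moves the localized part of an eigenstate off itself is due to Faure and Nonnenmacher \cite{FN} and to Brooks \cite{Br}. Uncertainty principles were brought to the entropy problem in \cite{AN}. Here we keep $m$ fixed while the eigenvalue tends to infinity, which lets us compare all the corners at once.

\begin{proof}[\textbf{Proof of Theorem \ref{tMain}}]
By Proposition \ref{pBounded} we may assume that $\J=\{1,\dots,d\}$. Let $\nu$ be an ergodic component of $\mu$ for the group $A(\R^d)$. Since $d\geq2$, Poincar\'e recurrence shows that $\nu$ is recurrent under $\prod_{i\neq j}G_i$ for each $j$. The entropy of the $A_j$-ergodic components of $\nu$ is an $A(\R^d)$-invariant function, so it is constant. If it is positive for some $j$, then $\nu=\vol$ by (L). Otherwise $h_\nu(A(\one))=0$ by (H).

Thus $\mu=w\,\vol+\nu_0$, where $\nu_0$ has mass $1-w$ and zero entropy under $A(\one)$. Apply Lemma \ref{lCover} to $\nu_0$ with $\epsilon=\frac12$. Proposition \ref{pThin} then gives $1-w\leq\limsup\mu(Z_m)\leq2^{-d}$.
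\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{tVar}}]
We may assume that $a$ is real with mean zero and that $1\in\J$. Let $\bar a$ be the average of $A(t)\cdot a$ over $t\in[0,T]^\J$. By Proposition \ref{pWeyl} and Cauchy--Schwarz,
\[|S_{\phi_k}(a)|^2\leq2\mu_k(\bar a^2)+O_a(\Lambda^{-1/2}).\]
The variance is therefore $\ll_a\norm{\bar a}_2^2+\Lambda^{-1/2}$, and $\norm{\bar a}_2^2\ll_aT^{-|\J|}$ by \eqref{eMix}.

For the second estimate, let $\bar a$ be instead the average in Lemma \ref{lLD}, with $n=\lfloor T/\ell\rfloor$, and let $B=\{|\bar a|>3\epsilon\}$. Then $\vol(B)\ll\Lambda^{-\kappa}$ with $\kappa=c'/(4\ell)$. If $|S_{\phi_k}(a)|>5\epsilon$ and $\Lambda$ is large, then $|\mu_k(\bar a)|>4\epsilon$, so $\mu_k(B)\geq\epsilon/\norm a_\infty$. Since $\sum_k\mu_k(B)\leq CN(\bL)\vol(B)$, the number of such $k$ is $\ll_{a,\epsilon}N(\bL)\Lambda^{-\kappa}$.
\end{proof}

Section \ref{sLift} gives a criterion for a vector to represent the lift. Propositions \ref{pThin} and \ref{pWeyl} are proved in sections \ref{sUP} and \ref{sWeyl}, and Proposition \ref{pBounded} in the appendix.

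\section{Micro Local Lift}\label{sLift}
\subsection{Definition}
Let $\phi,\J,\rho,\iota$ be as in section \ref{sPS}. For $a\in C(Y_\J)$ define the operator $B(a)=\iota^*a\,\iota$ on $L^2(\R^\J)$. It satisfies $\norm{B(a)}\leq\norm a_\infty$ and
\begin{equation}\label{eCov}
\rho(g)B(a)\rho(g)^{-1}=B(g\cdot a).
\end{equation}
By \eqref{eRaise}, the lift of \cite{Ze87,Li01,Ke} is given on $C^\infty(Y_\J)$ by
\[S_\phi(a)=\sum_{n\in\Z^\J}\pr{B(a)e_n}{e_0}.\]
This representation theoretic point of view is that of \cite{SV}.

\subsection{Positivity and invariance}
The next lemma refines the raising operator argument of \cite{Li01,Ke}.

\begin{lem}\label{lLift}
Let $v$ be a smooth unit vector in $L^2(\R^\J)$, supported in $\prod_j[-w_j,w_j]$. For all $a\in C^\infty(Y_\J)$ and $t\in\R^\J$,
\[\int_Ya(yA(t))|\iota v(y)|^2dy=S_\phi(a)+O_a\Big(\sum_{j\in\J}\Big(e^{t_j}w_j+e^{-t_j}\frac{\norm{\partial_jv}}{r_j}\Big)\Big).\]
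\end{lem}
\begin{proof}
Replacing $v$ by $\rho(A(-t))v$, we may assume that $t=0$. Decompose $a=\sum_{l\in\Z^\J}a_l$ with $W_ja_l=2il_ja_l$. Then $B(a_l)e_n=\beta_l(n)e_{n+l}$ with $|\beta_l(n)|\leq\norm{a_l}_\infty$, and $S_\phi(a)=\sum_l\beta_l(-l)$. In particular $S_\phi(a)=O_a(1)$, so we may also assume that all $w_j\leq1$.

Let $n'$ be obtained from $n$ by adding $1$ to $n_j$. Applying the identity $[E_j^+,B(a_l)]=B(E_j^+a_l)$ to $e_n$ gives
\[\big|(2ir_j+1+2n_j+2l_j)\beta_l(n)-(2ir_j+1+2n_j)\beta_l(n')\big|\leq\norm{E_j^+a_l}_\infty.\]
Hence $|\beta_l(n')-\beta_l(n)|\leq c_l/r_j$, where $c_l$ depends only on $a$ and decays faster than any power of $\norm l$. It follows that
\[|\beta_l(n)-\beta_l(-l)|\leq c_l\sum_j\frac{|n_j|+|l_j|}{r_j}.\]
The shift $e_n\mapsto e_{n+l}$ is multiplication by $\chi_l(x)=\exp(2i\sum_jl_j\theta(x_j))$. Therefore
\[\norm{B(a_l)v-\beta_l(-l)\chi_lv}\leq c_l\sum_j\frac{\norm{W_jv}+|l_j|}{r_j}.\]
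The support condition gives $\norm{\chi_lv-v}\leq2\sum_j|l_j|w_j$ and $\norm{W_jv}\leq3r_jw_j+2\norm{\partial_jv}$. Also $1\leq2\norm{x_jv}\norm{\partial_jv}\leq2\norm{\partial_jv}$. Summing over $l$, we get
\[\norm{B(a)v-S_\phi(a)v}\ll_a\sum_j\big(w_j+\norm{\partial_jv}/r_j\big),\]
and it remains to take the inner product with $v$.
\end{proof}

Fix a unit vector $\chi\in L^2(\R)$ that is smooth and supported in $[-1,1]$. Given a sequence $\phi_n$ with $r_{n,j}\to\infty$ for $j\in\J$, let $\Phi_n$ be the image under $\iota_n$ of $\prod_jr_{n,j}^{1/4}\chi(r_{n,j}^{1/2}x_j)$. The lemma shows that if $S_{\phi_n}\to\mu$ on $C^\infty(Y_\J)$, then
\begin{equation}\label{ePos}
\mu=\lim_{n\to\infty}|\Phi_n|^2\,\vol ,
\end{equation}
and that this probability measure is invariant under $A_j$ for $j\in\J$.

\section{An Uncertainty Principle}\label{sUP}
Throughout this section $\J=\{1,\dots,d\}$, and $\phi_n$ is a sequence with quantum limit $\mu$.

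\subsection{The corners of the Ehrenfest box}
Put $\sigma_j=(\pi/r_{n,j})^{1/2}$, suppressing the dependence on $n$. Define the unitary dilation
\[D_nf(x)=(\sigma_1\cdots\sigma_d)^{-1/2}f(x_1/\sigma_1,\dots,x_d/\sigma_d)\]
and the isometry $I_n=\iota_nD_n:L^2(\R^d)\to L^2(Y)$. For $\alpha\in\{\pm1\}^d$ let $g_{n,\alpha}=A(t)$ with $t_j=\alpha_j\log(1/\sigma_j)$. Let $\F_\alpha$ be the Fourier transform, with kernel $e^{-2\pi ix\xi}$, in those variables $x_j$ for which $\alpha_j=-1$.

\begin{lem}\label{lCorner}
For all $\alpha\in\{\pm1\}^d$, $b\in C(Y)$ and $f\in L^2(\R^d)$,
\[\lim_{n\to\infty}\int_Yb(yg_{n,\alpha})|I_nf(y)|^2dy=\int_{\R^d}\mu(u_\alpha(x)\cdot b)\,|\F_\alpha f(x)|^2dx.\]
\end{lem}
\begin{proof}
The integral on the left is $\pr{Q_n(b)f}{f}$, where
\[Q_n(b)=D_n^{-1}B_n(g_{n,\alpha}\cdot b)D_n.\]
The maps $Q_n$ are linear, positive, unital and contractive. By compactness it is enough to treat a subsequence along which $Q_n(b)\to Q(b)$ in the weak operator topology for every $b$.

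For $s\in\R^d$ write $\sigma s=(\sigma_js_j)_j$. In a single variable, \eqref{ePS} shows that $D_n^{-1}\rho(u_+(\sigma s))D_n$ sends $f$ to $f(\cdot+s)$, while $D_n^{-1}\rho(u_-(\sigma s))D_n$ sends $f$ to
\[|1+\sigma^2sx|^{-1-2ir}f\big(x/(1+\sigma^2sx)\big).\]
As $r\sigma^2=\pi$, the latter tends in $L^2$ to $e^{-2\pi isx}f(x)$. This is clear for $f\in C_c(\R)$, and follows for all $f$ by unitarity. Thus, for each $\beta\in\{\pm1\}^d$, the operators $D_n^{-1}\rho(u_\beta(\sigma s))D_n$ converge strongly to a unitary operator $V_\beta(s)$. After conjugation by $\F_\alpha$, the operator $V_\alpha(s)$ becomes $f\mapsto f(\cdot+s)$, and $V_{-\alpha}(s)$ becomes multiplication by $\exp(-2\pi i\sum_j\alpha_js_jx_j)$.

By \eqref{eConj},
\[u_\alpha(\sigma s)g_{n,\alpha}=g_{n,\alpha}u_\alpha(s),\qquad
u_{-\alpha}(\sigma s)g_{n,\alpha}=g_{n,\alpha}u_{-\alpha}(\sigma^2s).\]
Using \eqref{eCov} and the uniform continuity of $b$, we get in the limit
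\[V_\alpha(s)Q(b)V_\alpha(s)^{-1}=Q(u_\alpha(s)\cdot b),\qquad
V_{-\alpha}(s)Q(b)V_{-\alpha}(s)^{-1}=Q(b).\]
By the second identity, $\F_\alpha Q(b)\F_\alpha^{-1}$ commutes with multiplication by every character. It is therefore multiplication by some $q_b\in L^\infty(\R^d)$. The first identity reads $q_b(\cdot+s)=q_{u_\alpha(s)\cdot b}$. In particular
\[\norm{q_b(\cdot+s)-q_b}_\infty\leq\norm{u_\alpha(s)\cdot b-b}_\infty,\]
so $q_b$ has a continuous representative. Then $\nu(b)=q_b(0)$ defines a probability measure on $Y$, and $q_b(x)=\nu(u_\alpha(x)\cdot b)$.

It remains to show that $\nu=\mu$. Let $b$ be smooth, and for $\lambda>1$ put $f_\lambda(x)=\prod_j\lambda^{\alpha_j/2}\chi(\lambda^{\alpha_j}x_j)$. Apply Lemma \ref{lLift} to $v=D_nf_\lambda$, for which $w_j=\sigma_j\lambda^{-\alpha_j}$ and $\norm{\partial_jv}\ll1/w_j$. The number $e^{t_j}w_j$ equals $1/\lambda$ if $\alpha_j=1$, and $\pi\lambda/r_{n,j}$ if $\alpha_j=-1$. In both cases the $j$th error term is $O_b(1/\lambda+\lambda/r_{n,j})$. Hence
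\[\int_{\R^d}q_b\,|\F_\alpha f_\lambda|^2dx=\pr{Q(b)f_\lambda}{f_\lambda}=\mu(b)+O_b(1/\lambda).\]
As $\lambda\to\infty$, the densities $|\F_\alpha f_\lambda|^2$ concentrate at the origin. So $\nu(b)=\mu(b)$.
\end{proof}

\subsection{Two bases}
For a large integer $R$ and $0\leq p<R^2$, define $f_p^\pm\in L^2(\R)$ by
\[\widehat{f_p^+}(\xi)=R^{-1/2}1_{[0,R]}(\xi)e^{-2\pi ip\xi/R},\qquad
f_p^-=\frac1R\sum_{q=0}^{R^2-1}e^{2\pi ipq/R^2}f_q^+.\]
These are two orthonormal bases of the same space $V_R$, and $|\pr{f_p^+}{f_q^-}|=1/R$. Evaluating an integral and a geometric sum gives
\[|f_p^+(x)|^2\leq\frac1{4R(x-p/R)^2},\qquad
|\widehat{f_p^-}(\xi)|^2\leq\frac{1_{[0,R]}(\xi)}{4R\,\dist(\xi-p/R,R\Z)^2}.\]
For $p\in\{0,\dots,R^2-1\}^d$ let $f_p^\alpha=\bigotimes_jf_{p_j}^{\alpha_j}$. For each $\alpha$ these vectors form an orthonormal basis of $V_R^{\otimes d}$, and
\begin{equation}\label{eOrth}
|\pr{f_p^\alpha}{f_q^\beta}|\leq1/R\qquad\text{if }\alpha\neq\beta.
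\end{equation}
If $0<\eta\leq1$ and $p/R\in[1,R-1]^d$, the pointwise bounds give
\begin{equation}\label{eConc}
\int_{\norm{x-p/R}_\infty\leq\eta}|\F_\alpha f_p^\alpha(x)|^2dx\geq1-\frac d{R\eta}.
\end{equation}

\subsection{Proof of Proposition \ref{pThin}}
Abbreviate $\Omega=\Omega_{m\one}$ and write $Z_m=\bigcup_iy_i\Omega(\delta)$. Choose a continuous $b:Y\to[0,1]$ that equals $1$ on $\bigcup_iy_i\Omega(3\delta)$ and vanishes outside $\bigcup_iy_i\Omega(4\delta)$. With $\eta=\delta e^{-m}$ we have
\begin{equation}\label{eb}
\mu(u_\alpha(x)\cdot b)\geq\mu(Z_m)\qquad\text{for }\norm x_\infty\leq\eta.
\end{equation}
Fix a large $M$ and put $R=\lceil M/\eta\rceil$. We will let $n$, then $m$, and then $M$ tend to infinity.

We first show that for every $z\in Y$ and every $\alpha$,
\begin{equation}\label{eSparse}
\sharp\{p:b(zu_\alpha(-p/R))\neq0\}\ll_Me^{m/2}.
\end{equation}
Suppose that $z'$ and $z'u_\alpha(s)$ both lie in $y_i\Omega(4\delta)$, with $\norm s_\infty\leq\delta e^m$. Then $z'u_\alpha(s)=z'g$ for some $g\in\Omega(12\delta)$. Let $h=A(-m\alpha)$. The elements $h^{-1}u_\alpha(s)h=u_\alpha(e^{-m}s)$ and $h^{-1}gh$ lie in $\Omega_0(12\delta)$, and they move $z'h$ to the same point. So they are equal, and $\norm s_\infty\leq12\eta$. Consequently, a cube of side $\delta e^m$ contains only $O((R\eta)^d)=O_M(1)$ points $p/R$ with $zu_\alpha(-p/R)\in y_i\Omega(4\delta)$. The box $[0,R]^d$ is covered by $O_M(1)$ such cubes, and summing over $i$ gives \eqref{eSparse}.

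Choose pointwise representatives of the functions $I_nf$, $f\in V_R^{\otimes d}$, depending linearly on $f$. Fix $y\in Y$, and consider the family of all vectors $f_p^\alpha$ for which
\[b(yg_{n,\alpha}u_\alpha(-p/R))\neq0.\]
By \eqref{eSparse} it has $O_M(e^{m/2})$ members. By \eqref{eOrth}, the off-diagonal entries of its Gram matrix have size at most $1/R\leq e^{-m}$. So the Gram matrix has norm at most $1+O_M(e^{-m/2})$, uniformly in $y$ and $n$. The linear functional $f\mapsto I_nf(y)$ on $V_R^{\otimes d}$ has squared norm $\sum_p|I_nf_p^{\one}(y)|^2$. Therefore
\[\sum_{\alpha,p}b(yg_{n,\alpha}u_\alpha(-p/R))\,|I_nf_p^\alpha(y)|^2
\leq\big(1+O_M(e^{-m/2})\big)\sum_p|I_nf_p^{\one}(y)|^2.\]

Integrate over $y$. The sum on the right integrates to $R^{2d}$. On the left we apply Lemma \ref{lCorner} to the functions $u_\alpha(-p/R)\cdot b$. Letting $n\to\infty$ gives
\[\sum_{\alpha,p}\int_{\R^d}\mu(u_\alpha(x-p/R)\cdot b)\,|\F_\alpha f_p^\alpha(x)|^2dx\leq\big(1+O_M(e^{-m/2})\big)R^{2d}.\]
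All terms are nonnegative. By \eqref{eConc} and \eqref{eb}, each term with $p/R\in[1,R-1]^d$ is at least $(1-d/M)\mu(Z_m)$. There are $2^d$ choices of $\alpha$, so
\[2^d\,(1-2/R)^d\,(1-d/M)\,\mu(Z_m)\leq1+O_M(e^{-m/2}).\]
Let $m\to\infty$ and then $M\to\infty$.\qed

\section{A Local Weyl Bound}\label{sWeyl}
We prove Proposition \ref{pWeyl} by applying Bessel's inequality to a test function $F=\bigotimes_jF_j$ on $\G$. Note that all parameters $r_{k,j}$ with $k\in\I(\bL)$ are real.

For $j\in\J$ put $\zeta_j(x)=L_j^{1/4}\chi(L_j^{1/2}x)$. For a small constant $c>0$ let
\[\Theta_j=\{u_+(s)A(t)u_-(s'):\ |s|,|s'|\leq cL_j^{-1/2},\ |t|\leq c\}.\]
Suppose that $|r-L_j|\leq\frac12$. By \eqref{ePS}, the groups $\rho_r(u_+(s))$, $\rho_r(u_-(s))$ and $e^{-iL_jt}\rho_r(A(t))$ have generators
\[\partial_x,\qquad-(1+2ir)x-x^2\partial_x,\qquad\tfrac12+i(r-L_j)+x\partial_x.\]
These send $\zeta_j$ to vectors of norm $O(L_j^{1/2})$, $O(L_j^{1/2})$ and $O(1)$ respectively. We can thus fix $c$ so that $\norm{e^{-iL_jt}\rho_r(g)\zeta_j-\zeta_j}\leq\frac12$ for all $g=u_+(s)A(t)u_-(s')\in\Theta_j$.

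Let $F_j(g)=e^{-iL_jt}/|\Theta_j|$ on $\Theta_j$ and $F_j=0$ elsewhere, where $|\Theta_j|\asymp1/L_j$ is the Haar volume. Then $\norm{F_j}_2^2\ll L_j$ and $\norm{\rho_r(F_j)\zeta_j}\geq\frac12$. By \eqref{ePS} again, each $\rho_r(g)\zeta_j$ with $g\in\Theta_j$ is smooth, is supported in $|x|\ll L_j^{-1/2}$, and has derivative of norm $O(L_j^{1/2})$. The same then holds for $\rho_r(F_j)\zeta_j$.

For $j\notin\J$, let $F_j$ be the bi-$K_j$-invariant function with Selberg transform $\psi(r-L_j)+\psi(r+L_j)$. Here $\psi\geq0$ is a fixed even function with $\hat\psi\in C_c^\infty(\R)$ and $\psi\geq1$ on $[-\frac12,\frac12]$. The support of $F_j$ lies in a fixed compact set, and $\norm{F_j}_2^2\ll L_j$ by the Plancherel formula.

Let $v_k$ be the normalization of $\bigotimes_{j\in\J}\rho_{r_{k,j}}(F_j)\zeta_j$, and put $\mu_k=|\iota_kv_k|^2\vol$. Lemma \ref{lLift} gives
\[\mu_k(A(t)\cdot a)=S_{\phi_k}(a)+O_a(\Lambda^{-1/4})\qquad\text{for }t\in[0,T]^\J.\]
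The functions $\iota_k(\bigotimes_j\zeta_j)$, $k\in\I(\bL)$, are orthonormal. The operator $f\mapsto\int_\G F(g)\,g\cdot f\,dg$ sends them to $c_k\iota_kv_k$ with $c_k\geq2^{-d}$. Its kernel on $Y$ is a constant multiple of $\sum_\gamma F(z^{-1}\gamma g)$, a sum with boundedly many nonzero terms. By Bessel's inequality, for every $y=\Gamma z$,
\[\sum_{k\in\I(\bL)}|\iota_kv_k(y)|^2\ll\int_Y\Big|\sum_{\gamma\in\Gamma}F(z^{-1}\gamma g)\Big|^2dg\ll\norm F_2^2\ll L_1\cdots L_d.\]
Since $L_1\cdots L_d\ll N(\bL)$, this proves the proposition.\qed

\appendix
\section{Bounded Partial Eigenvalues}
We prove Proposition \ref{pBounded} by adapting the argument of Brooks and Lindenstrauss \cite{BL}. It is enough to work on a finite cover of $X$. By Margulis's arithmeticity theorem, we may thus assume that $\Gamma$ is torsion free and comes from norm one elements of an order in a quaternion division algebra over a totally real field.

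Let $s=\lim r_{n,d}$. The functions $\Phi_n$ in \eqref{ePos} are eigenfunctions of $\triangle_d$ with parameter $r_{n,d}$. For a compact $K_d$-invariant set $Z\subseteq Y$ define
\[\V(Z,t)=\sup_{y\in Y}\big|\{g\in G_d:\ \dist(gi,i)\leq t,\ yg\in Z\}\big|,\]
where $|\cdot|$ is Haar measure on $G_d$.

\subsection{Propagation}
\begin{lem}\label{lProp}
There is a constant $C$, depending on $s$, with the following property. For every integer $M\geq2$ there are arbitrarily large $q$ such that, for all compact $K_d$-invariant $Z$,
\[(M-1)\mu(Z)^2\leq C+CMe^{-q/2}\,\V(Z,Mq).\]
\end{lem}
\begin{proof}
Let $\psi$ be the square of the Fourier transform of a real, even, smooth function supported in $[-\frac12,\frac12]$, chosen so that $\psi(s)=1$. (In this proof the Fourier kernel is $e^{izu}$.) Then $\psi\geq0$ on $\R\cup i\R$. Take $q\geq2$, with $qs\in2\pi\Z$ if $s$ is real, and put
\[h(z)=2\psi(z)\sum_{l=1}^{M-1}\Big(1-\frac lM\Big)\cos(lqz).\]
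Then $h(s)\geq M-1$, and $h\geq0$ on $i\R$. Positivity of the Fej\'er kernel gives $h\geq-\psi\geq-C$ on $\R$.

For $t\geq2$, the Fourier transform $g_t$ of $\psi(z)\cos(tz)$ is supported within distance $1$ of $\pm t$, and has uniformly bounded derivative. By Selberg's inversion formula, the corresponding radial kernel at distance $\varrho$ is a constant multiple of
\[\int_\varrho^\infty\frac{g_t'(u)\,du}{\sqrt{\cosh u-\cosh\varrho}}.\]
This vanishes for $\varrho>t+1$, and the substitution $w=\cosh u$ shows that it is $O(e^{-t/2})$. So the kernel with Selberg transform $h$ is $O(Me^{-q/2})$ and is supported in the ball of radius $Mq$.

Let $\mathcal T$ be convolution with this kernel in the factor $G_d$. On $L^2(Y/K_d)$ we have $\mathcal T+C\geq0$ and $\mathcal T\Phi_n=h(r_{n,d})\Phi_n$. Take a continuous $K_d$-invariant $b:Y\to[0,1]$ that equals $1$ on $Z$, and put $f=b\Phi_n$. Then
\[h(r_{n,d})|\pr f{\Phi_n}|^2\leq\pr{(\mathcal T+C)f}f\leq C+O(Me^{-q/2})\,\V(\operatorname{supp}b,Mq),\]
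where the last step is Schur's test. Let $n\to\infty$, so that $\pr f{\Phi_n}\to\mu(b)\geq\mu(Z)$. Finally, let $\operatorname{supp}b$ decrease to $Z$. The volumes in the definition of $\V$ form a decreasing sequence of upper semicontinuous functions on the compact space $Y$, so their suprema converge to $\V(Z,Mq)$.
\end{proof}

\subsection{Counting returns}
Put $\tau=(1,0,\dots,0)$.

\begin{lem}\label{lReturn}
There is $C_1>0$ such that $\V(y_0\Omega_{m\tau}(\delta)K_d,t)\ll t$ for all $y_0\in Y$, $t\geq1$ and $m\geq C_1t$.
\end{lem}
\begin{proof}
Write $y_0=\Gamma z$ and $\Omega=\Omega_{m\tau}(\delta)K_d$. At the cost of replacing the radius $t$ by $2t$, we may take the point $y$ in the supremum to be $y_0\omega$ with $\omega\in\Omega$. If $yg\in y_0\Omega$, then $z^{-1}\gamma z\in\omega g\Omega^{-1}$ for some $\gamma\in\Gamma$. Each $\gamma$ accounts for a set of $g$ of bounded volume. So it suffices to show that the set $\mathcal S$ of these $\gamma$ has $O(t)$ elements.

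For $\gamma\in\mathcal S$, the first component of $z^{-1}\gamma z$ is within $O(e^{-m})$ of a bounded diagonal matrix, the last has norm $O(e^t)$, and the others are bounded. For $\gamma,\gamma'\in\mathcal S$, lifted to the order, the algebraic integer $\operatorname{tr}[\gamma,\gamma']-2$ thus has one conjugate of size $O(e^{-m})$ and one of size $O(e^{4t})$, and the rest are bounded. If $C_1$ is large it must vanish. Since the algebra has no nonzero nilpotents, $[\gamma,\gamma']=1$.

The group generated by $\mathcal S$ is therefore simultaneously diagonalizable over $\mathbb C$ in each factor, with eigenvalues $\lambda_j(\gamma)^{\pm1}$. The map $\gamma\mapsto(2\log|\lambda_j(\gamma)|)_j$ is a homomorphism to $\R^d$. The length of the image of $\gamma$ is its translation length on $\mathbb H^d$, which is bounded below for $\gamma\neq1$ because $X$ is a compact manifold. So $\mathcal S$ maps injectively to a uniformly separated set. This set lies in a box with $d-1$ bounded sides and one side of length $O(t)$.
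\end{proof}

\subsection{Proof of Proposition \ref{pBounded}}
We check the two hypotheses of (L) with $j=1$.

Suppose that $\mu$ is not recurrent under $G_d$. Then there are $t_0$ and a compact set $Z$ of positive measure such that $y,yg\in Z$ with $g\in G_d$ forces $\dist(gi,i)\leq t_0$. Hence $\V(ZK_d,t)$ is bounded in $t$. Letting $q\to\infty$ in Lemma \ref{lProp} gives $(M-1)\mu(Z)^2\leq C$ for every $M$, a contradiction. So $\mu$ is recurrent under $G_d$, and hence under $\prod_{i\neq1}G_i$.

Next, let $\nu$ be the part of $\mu$ formed by its $A_1$-ergodic components of zero entropy. Fix $M$, and apply Lemma \ref{lCover} to $\nu$ with $\epsilon=1/(4C_1M)$. For $m=\lceil C_1Mq\rceil$, Lemma \ref{lReturn} gives $\V(Z_mK_d,Mq)\ll Mq\,e^{q/4}$. Letting $q\to\infty$ in Lemma \ref{lProp}, we get $(M-1)\nu(Y)^2\leq C$. As $M$ is arbitrary, $\nu=0$. By (L), $\mu=\vol$.\qed

\end{document}
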